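# Triple ergodic averages: divergence for $p<1.42$ and a maximal inequality for $p>3/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demeter showed that Furstenberg's triple averages can be almost everywhere unbounded for $L^p$ functions when $p<1.2789\ldots$. They were known to be bounded when $p>2$. We raise the first exponent to $1.4216\ldots$ and lower the second to $3/2$. The new examples also apply to the trilinear Hilbert transform. For the upper bound we extend Lacey's bilinear maximal theorem from $r>2/3$ to the full range $r>1/2$.

## 1. Results

Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$, and put
$$\mathcal M(f_1,f_2,f_3)(x)=\sup_{N\ge1}\frac1N\sum_{n=1}^N|f_1(T^nx)f_2(T^{2n}x)f_3(T^{3n}x)|.$$
Let $p_c$ be the infimum of the $p$ for which this is finite almost everywhere, in every system and for all $f_j\in L^p$. On $\mathbb R$ define, for $\beta\ne0,1$,
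$$H_3(f_1,f_2,f_3)(x)=\mathrm{p.v.}\!\int\prod_{j=1}^3f_j(x+jt)\frac{dt}t,\qquad M_\beta(f,g)(x)=\sup_{s>0}\frac1{2s}\int_{-s}^s|f(x+t)g(x+\beta t)|\,dt.$$

### Previous results

Demeter [D] proved that $p_c\ge\log24/\log12=1.2789\ldots$, and that $H_3$ does not map $L^p\times L^p\times L^p$ to $L^{p/3}$ below this exponent. Lacey [L] proved that $M_\beta$ maps $L^p\times L^q$ to $L^r$ when $p,q>1$ and $1/r=1/p+1/q<3/2$. This gives $p_c\le2$ [DTT]. To my knowledge neither bound on $p_c$ has been improved.

The operator $H_3$ is now known to be bounded for $p=3$ [O] and for $2<p<6$ [H1]; the latter paper cites Demeter's example as the known obstruction. The bilinear maximal function fails on $L^1\times L^1$ [AB]. Its boundedness for $1/2<r\le2/3$ has remained open, as has that of the bilinear Hilbert transform. See [H2, AG] for recent work at the two ends of this range.

### New results

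Let $\zeta=\frac{27}{100}+\frac{\mathrm i}{16}$ and
$$p_*=\frac{\log|\zeta(4\zeta-1)(3\zeta-1)|}{\log(1/16)}=1.4216\ldots$$
The three factors have squared moduli $0.07680625$, $0.0689$ and $0.07125625$.

**Theorem A.** *Let $1\le p<p_*$. In every ergodic system on a nonatomic probability space there is $0\le F\in L^p$ with*
$$\limsup_{N\to\infty}\frac1N\sum_{n=1}^NF(T^nx)F(T^{2n}x)F(T^{3n}x)=\infty\quad\text{a.e.}$$
*Moreover, $H_3$ is not bounded from $L^p\times L^p\times L^p$ to $L^{p/3,\infty}$, even on indicator functions.*

**Theorem B.** *For every real $\beta\ne0,1$ and all $1<p,q<\infty$, the operator $M_\beta$ is bounded from $L^p\times L^q$ to $L^r$, where $1/r=1/p+1/q$.*

**Corollary C.** *Let $k\ge2$, let $a_1,\dots,a_k$ be distinct nonzero integers, and let $1<p_j<\infty$ satisfy $1/r=\sum1/p_j<2$. In every system,*
$$\Big\|\sup_N\frac1N\sum_{n=1}^N\prod_{j=1}^k|f_j\circ T^{a_jn}|\Big\|_r\le C\prod_{j=1}^k\|f_j\|_{p_j}.$$

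Thus the interval $[1.2789\ldots,\,2]$ for $p_c$ narrows to
$$1.4216\ldots\le p_c\le 3/2 .$$
The exact value of $p_c$ is not determined here.

Christ's examples [Chr] (see also [D]) give, for each $p<3/2$, some triple $(a_1,a_2,a_3)$ for which the maximal inequality fails on $L^p$. So $3/2$ is the sharp threshold for validity with all triples of slopes. For $k=2$, Corollary C and density extend Bourgain's double recurrence theorem [B] to $L^p\times L^q$ for all $p,q>1$.

### Methods

The link between these operators and sum–difference problems is due to Christ [Chr]. Theorem A replaces Demeter's digit sets by lattice points in high-dimensional balls. This choice is related to the Gaussian near-extremizers discussed in [T].

The proof of Theorem B has three steps.

1. We reduce the supremum to a family of intervals of controlled total length (§4). As in [B], one function is decomposed by the size of its local Fourier coefficients.
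2. On those intervals we majorize the averages by averages of positive combinations of Riesz products of polylogarithmic degree (§§5–6). This uses the sifting idea of Kelley and Meka [KM] and the almost-periodicity method of Croot–Sisask [CS] and Sanders [S].
3. For a pair of such Riesz products, only polylogarithmically many scales matter (§7).

Apart from textbook facts, we quote only multilinear interpolation, transference, and Pisier's martingale inequality.

We write $e(x)=e^{2\pi\mathrm ix}$ and $\mathbb T=\mathbb R/\mathbb Z$. The uncentered Hardy–Littlewood maximal operator is $M$, and $\kappa I$ is the concentric dilate of an interval $I$. From §3 on, implied constants may depend on $\beta$.

## 2. Proof of Theorem A

**Lemma 1.** *Let $1\le p<p_*$ and $W>0$. There are a prime $N$, sets $E,S_1,S_2,S_3\subset\mathbb Z_N$ with $|E|\ge N/32$, and a positive number*
$$\lambda\ge W\prod_j(|S_j|/N)^{1/p}$$
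*such that each $x\in E$ has at least $\lambda N$ values of $n\in\mathbb Z_N$ with $x+jn\in S_j$ for $j=1,2,3$.*

*Proof.* Write $\zeta=\theta+\mathrm i\rho$. Since $p<p_*$, we can choose
$$\sigma_1>|\zeta|,\quad\sigma_2>|4\zeta-1|,\quad\sigma_3>|3\zeta-1|\qquad\text{with}\qquad(\sigma_1\sigma_2\sigma_3)^{1/p}<\rho.$$
For $x\in\mathbb R^d$ with $|x|\le R$, consider the convex body
$$C_x=\{\theta x+z:\ |z|\le\rho R,\ |x\cdot z|\le\eta R^2\}.$$
For $u\in C_x$, expanding the square gives $|ku-lx|^2\le(|k\zeta-l|^2+O_{k,l}(\eta))R^2$. We can therefore fix $\eta>0$, independently of $d$, so that
$$|u|\le\sigma_1R,\qquad|4u-x|\le\sigma_2R,\qquad|3u-x|\le\sigma_3R.\tag{1}$$

The mean of $(x\cdot z)^2$ over the ball $|z|\le\rho R$ is at most $R^4/d$. Hence, for large $d$, the body $C_x$ has at least $3/4$ of the volume of that ball. Fix such a $d\ge2$, and then take $R$ large.

Let $B=\{x\in\mathbb Z^d:|x|\le R\}$. The number of lattice points in a convex body of diameter at most $2R$ is its volume plus $O_d(R^{d-1})$. So for each $x\in B$ we can choose $U_x\subset C_x\cap\mathbb Z^d$ of size $m=\lceil\rho^d|B|/2\rceil$. Also, the ball of radius $\sigma_jR$ contains at most $2\sigma_j^d|B|$ lattice points.

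For $x\in B$ and $u\in U_x$ put $t=2u-x$. Then
$$x+t=2u,\qquad x+2t=4u-x,\qquad x+3t=2(3u-x).$$
By (1), the set $V_j$ of all the points $x+jt$ has at most $2\sigma_j^d|B|$ elements.

Choose a prime $N$ with $8|B|\le N\le16|B|$; then $N>2R$. Let $\pi:\mathbb Z^d\to\mathbb Z_N$ be a uniformly random homomorphism. It annihilates a given nonzero vector of length at most $2R$ with probability $1/N$.

Call $(x,u)$ *good* if no other point of $B$ has the same image as $x$, and no other point of $U_x$ has the same image as $u$. Each pair is good with probability at least $3/4$. Fix $\pi$ for which at least $3/4$ of the pairs are good. Then at least half of the points $x\in B$ belong to at least $m/2$ good pairs.

Let $E$ be the image of those points, and let $S_j=\pi(V_j)$. Then $|E|\ge N/32$ and $|S_j|/N\le\sigma_j^d$. The good pairs with a given $x$ have distinct values of $\pi(t)$, so we may take $\lambda=m/(2N)\ge\rho^d/64$. This exceeds $W(\sigma_1\sigma_2\sigma_3)^{d/p}$ if $d$ was chosen large enough. ∎

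**Ergodic averages.** Take a Rokhlin tower $Y,TY,\dots,T^{4N-1}Y$ of total measure at least $1/2$. Let $A_j$ be the union of the levels $T^lY$ with $l\bmod N\in S_j$, and put
$$f_W=\sum_{j=1}^3(|S_j|/N)^{-1/p}1_{A_j}.$$
Then $\|f_W\|_p\le3$. On the levels with $0\le l<N$ and $l\in E$, the average of length $N$ shows that $\mathcal M(f_W,f_W,f_W)\ge W$. These levels have total measure at least $1/256$.

Let $f=\sum_{k\ge1}2^{-k}f_{16^k}\in L^p$. For each $k$ we have $\mathcal M(f,f,f)\ge2^k$ on a set of measure at least $1/256$. So $\mathcal M(f,f,f)=\infty$ on a set of positive measure.

Now put $F=\sum_{l\ge0}2^{-l}f\circ T^l$. Then $\mathcal M(F,F,F)\ge8^{-l}\mathcal M(f,f,f)\circ T^l$ for every $l$, so by ergodicity $\mathcal M(F,F,F)=\infty$ a.e. Each individual average is finite a.e., so the limit superior is infinite.

**The Hilbert transform.** Let
$$A_j=\{l\in\mathbb Z\cap[0,6N):l\bmod N\in S_j\}+[-\tfrac12,\tfrac12],$$
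so that $|A_j|=6|S_j|$. Let $x$ be within $1/8$ of an integer $l\in[-N,0)$ with $l\bmod N\in E$. Since $x+t\in A_1$ forces $t\ge3/8$, the integrand defining $H_3(1_{A_1},1_{A_2},1_{A_3})(x)$ is nonnegative. It is at least $1/(2N)$ whenever $t$ is within $1/8$ of one of at least $\lambda N$ integers in $[N,2N)$.

Thus $H_3(1_{A_1},1_{A_2},1_{A_3})\ge\lambda/8$ on a set of measure at least $N/128$. Its $L^{p/3,\infty}$ quasinorm is therefore at least $c\,W\prod_j|A_j|^{1/p}$. As $W$ is arbitrary, Theorem A follows. ∎

## 3. Reductions for Theorem B

**Theorem 2.** *Let $f,g:\mathbb R\to[0,1]$ be integrable. For $\eta>0$ and $0<\lambda<1$,*
$$|\{M_\beta(f,g)>\lambda\}|\lesssim_\eta\lambda^{-1/2-\eta}\,\|f\|_1^{1/2}\|g\|_1^{1/2}.$$

**Deduction of Theorem B.** Consider the estimate
$$\lambda\,|\{M_\beta(1_A,1_B)>\lambda\}|^{a+b}\lesssim|A|^a|B|^b.$$
Only $\lambda<1$ matters. The estimate is then trivial for $(a,b)=(0,0)$. It holds at $(1,0)$ and $(0,1)$ by the Hardy–Littlewood theorem, and at $a=b=1/(1+2\eta)$ by Theorem 2. Geometric means give it throughout $(0,1)^2$.

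The multilinear Marcinkiewicz theorem [GLLZ] turns such restricted weak-type bounds at three noncollinear points into strong bounds inside their triangle. Theorem B follows.

**Deduction of Corollary C.** The case $k=2$ follows from Theorem B by transference from $\mathbb R$ to measure-preserving systems [DTT, Appendix].

For general $k$, choose $q_j\in(1/p_j,1]$ with $\sum q_j=2$. The vector $(q_j)$ is a convex combination $\sum_{i<j}\theta_{ij}(\mathbf e_i+\mathbf e_j)$. Hence, for nonnegative numbers $y_j$,
$$\prod_jy_j=\prod_{i<j}\big(y_i^{1/q_i}y_j^{1/q_j}\big)^{\theta_{ij}}.$$
Apply Hölder's inequality in $n$ and then in $x$. The case $k=2$ applies to the functions $|f_j|^{1/q_j}\in L^{p_jq_j}$, because $p_jq_j>1$.

**Grids.** A *grid* is a nested sequence of partitions of $\mathbb R$ into half-open intervals of lengths $s2^k$, $k\in\mathbb Z$. If $\mathcal D$ is a grid and $\kappa$ is odd, then $\{\kappa I:I\in\mathcal D\}$ is a union of $\kappa$ grids. Indeed, at each scale these intervals form $\kappa$ partitions. Since $2$ is invertible modulo $\kappa$, bisection maps these partitions bijectively to those at the next scale.

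Fix an odd integer $\kappa\ge1+2|\beta|$ and write $I^*=\kappa I$. Define
$$B_I(f,u)(x)=\frac{1_I(x)}{|I|}\int_If(y)\,u(x+\beta(y-x))\,dy.$$
This depends only on the values of $u$ on $I^*$.

We have $M_\beta(f,g)\le3\sup_IB_I(f,g)$, where $I$ ranges over the triples of standard dyadic intervals. Using the fact about grids twice, and then monotone convergence, it suffices to prove Theorem 2 for $\max_{I\in\mathcal T}B_I(f,g)$. Here $\mathcal T$ is a finite subset of a grid $\mathcal D$, and all the $I^*$ with $I\in\mathcal T$ lie in a second grid $\mathcal D^*$. Fix $f$, $g$ and $\mathcal T$.

Put
$$\|u\|_J^2=\frac1{|J|}\int_J|u|^2,\qquad[u]_J=\sup_{\xi\in\mathbb R}\Big|\frac1{|J|}\int_Ju(y)e(-\xi y)\,dy\Big|,\qquad z_I(\xi)=\frac1{|I|}\int_If(y)e(\beta\xi y)\,dy.$$
Then $|z_I|\le1$, the function $|z_I|$ is $O(|I|)$-Lipschitz, and $\int|z_I|^2\lesssim1/|I|$. For $x\in I$,
$$B_I(f,u)(x)=\int\widehat{u1_{I^*}}(\xi)\,z_I(\xi)\,e((1-\beta)\xi x)\,d\xi.$$
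Cauchy–Schwarz and Plancherel give
$$\|B_I(f,u)\|_\infty\lesssim\|u\|_{I^*},\qquad\|B_I(f,u)\|_2^2\lesssim[u]_{I^*}^2\,|I|.\tag{2}$$

## 4. Few intervals suffice

A maximum over an empty family is taken to be $0$.

**Proposition 3.** *For $0<\epsilon<1$ there are $\mathcal S\subset\mathcal T$ and a function $\mathcal E\ge0$ such that*
$$\sum_{I\in\mathcal S}|I|\lesssim\epsilon^{-94}\|g\|_1,\qquad\|\mathcal E\|_2^2\lesssim\epsilon^2\|g\|_1,\qquad\max_{I\in\mathcal T}B_I(f,g)\le\max_{I\in\mathcal S}B_I(f,g)+C\epsilon+\mathcal E.$$

Put $\gamma=\epsilon^{12}$ and $\rho=\gamma^4$. For a trigonometric polynomial $P=\sum c_\xi e(\xi\,\cdot)$ with real frequencies, let $\|P\|_A=\sum|c_\xi|$ and
$$\Gamma_J(P)=\|g-P\|_J^2+\rho\|P\|_A,\qquad\Gamma_J^{\min}=\inf_P\Gamma_J(P)\le1.$$
The parallelogram law gives
$$\|P-P'\|_J^2\le2\big(\Gamma_J(P)+\Gamma_J(P')-2\Gamma_J^{\min}\big).$$
So minimizing sequences converge in $L^2(J)$ to a function $h_J$. It satisfies
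$$\|P-h_J\|_J^2\le2(\Gamma_J(P)-\Gamma_J^{\min}),\qquad[g-h_J]_J\le\rho,\qquad\lim_{\epsilon\to0}\|g-h_J\|_J=0.\tag{3}$$
For the second statement, add $c\,e(\xi\,\cdot)$ to a minimizing sequence. If $a$ is the normalized Fourier coefficient of $g-h_J$ at $\xi$, this gives $2\operatorname{Re}(\bar ca)\le|c|^2+\rho|c|$ for all $c\in\mathbb C$. The third statement follows from the density of trigonometric polynomials in $L^2(J)$.

Write $Y_I=B_I(f,h_{I^*})$.

**Lemma 4.** *There is $\mathcal S\subset\mathcal T$ with $\sum_{I\in\mathcal S}|I|\lesssim\epsilon^2\rho^{-2}\|g\|_1$ such that*
$$|Y_I-Y_{\pi(I)}|\lesssim\epsilon\quad\text{on }I,\qquad\text{for every }I\in\mathcal T.$$
*Here $\pi(I)$ is the smallest member of $\mathcal S$ containing $I$, and $Y_{\pi(I)}=0$ if there is none.*

*Proof.* **Step 1: choosing polynomials.** Consider the intervals $J\in\mathcal D^*$ whose lengths lie between the least and the greatest $|I^*|$, $I\in\mathcal T$. We assign polynomials $P_J$ to them from the top scale down.

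Let $P$ be the polynomial of the parent of $J$, or $0$ at the top scale. If $\Gamma_J(P)\le\Gamma_J^{\min}+\gamma$, put $P_J=P$. Otherwise call $J$ a *stopping interval*, and choose $P_J$ with $\Gamma_J(P_J)\le\Gamma_J^{\min}+\gamma/2$.

The sum of $|J|\Gamma_J$ over one scale starts at $\|g\|_2^2\le\|g\|_1$. Passing polynomials to children leaves it unchanged, and each stop lowers it by at least $\gamma|J|/2$. So the family $\mathcal F$ of stopping intervals satisfies
$$\sum_{F\in\mathcal F}|F|\le2\gamma^{-1}\|g\|_1.\tag{4}$$
Every $J$ has $\Gamma_J(P_J)\le\Gamma_J^{\min}+\gamma\le2$. Together with (2) and (3), this gives
$$\rho\|P_J\|_A\le2,\qquad\|P_J\|_J\le3,\qquad|Y_I-B_I(f,P_{I^*})|\lesssim\epsilon.\tag{5}$$

For $F\in\mathcal F$, let $\mathcal T_F$ consist of those $I\in\mathcal T$ for which $F$ is the smallest stopping interval containing $I^*$. Call $I$ *exceptional* if $I^*$ shares an endpoint with a stopping interval of length at least $|I^*|$. The exceptional intervals have total length $\lesssim\sum_{\mathcal F}|F|$. If $I\in\mathcal T_F$ is not exceptional, then $I^*$ and its two neighbours of the same length all carry the polynomial $P_F$.

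**Step 2: $z_I$ is small on most of the spectrum of $P_F$.** Fix $F$, and write
$$P=P_F=\sum c_\xi e(\xi\,\cdot),\qquad\nu=\rho\sum|c_\xi|\delta_\xi.$$
The measure $\nu$ has mass at most $2$. If every member of $\mathcal T_F$ is exceptional, put all of them in $\mathcal S$. Otherwise let $I_0$ be a shortest nonexceptional member, and put $r=|I_0|$ and $J=I_0^*$. We claim that
$$\|z_I\|_{L^{3/2}(\nu)}\lesssim\gamma^{2/3}\quad\text{for every interval }I\text{ of length }r.\tag{6}$$

Let $\Omega=\{|z_I|>\gamma\}$. By the Lipschitz and $L^2$ bounds for $|z_I|$, any $1/r$-separated subset of $\Omega$ has $O(\gamma^{-3})$ points. So the $1/r$-neighbourhood $\Omega'$ of $\Omega$ has measure $O(\gamma^{-3}/r)$.

Let $m$ be the convolution of $1_{\Omega'}$ with the Fejér kernel $r\big(\frac{\sin\pi r\xi}{\pi r\xi}\big)^2$. Then $0\le m\le1$, $m\ge1/2$ on $\Omega$, and $\int m\lesssim\gamma^{-3}/r$. Its inverse Fourier transform $\check m$ is supported in $[-r,r]$. Hence on $J$ we have
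$$P=\sum c_\xi(1-m(\xi))\,e(\xi\,\cdot)+(P1_{3J})*\check m.$$

Since $I_0$ is not exceptional, (5) gives $\|P1_{3J}\|_1\lesssim r$. So the Fourier transform of the last term has $L^1$ norm $O(\gamma^{-3})$. Discretizing its Fourier integral, that term is a uniform limit on $J$ of trigonometric polynomials with $\|\cdot\|_A\lesssim\gamma^{-3}$. Substituting these gives
$$\Gamma_J^{\min}\le\Gamma_J(P)-\int m\,d\nu+C\rho\gamma^{-3}.$$
As $\Gamma_J(P)\le\Gamma_J^{\min}+\gamma$ and $\rho=\gamma^4$, we get $\nu(\Omega)\lesssim\gamma$. Thus $\int|z_I|^{3/2}d\nu\lesssim\gamma+\gamma^{3/2}$, which proves (6).

**Step 3: counting jumps.** Put in $\mathcal S$ all members of $\mathcal T_F$ shorter than $r$; these are exceptional. From the other members of $\mathcal T_F$ we select generations, and put these in $\mathcal S$ too. Generation $0$ consists of the maximal members. Inside each $I'$ of generation $n$, generation $n+1$ consists of the maximal $I$ with
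$$\|z_I-z_{I'}\|_{L^{3/2}(\nu)}>\epsilon\rho.$$

Let $G\subset F$ be the union of generation $0$. Define $Z:G\to L^{3/2}(\nu)$ by $Z=z_I$ on each $I\in\mathcal D$ of length $r$. Its average over any longer $I\in\mathcal D$ contained in $G$ is $z_I$.

Let $Z_n$ be the conditional expectation of $Z$ on the $\sigma$-algebra generated by generations $0,\dots,n$. Pisier's inequality [P], which says that $L^{3/2}$ has martingale cotype $2$, gives
$$\sum_n\int_G\|Z_{n+1}-Z_n\|_{L^{3/2}(\nu)}^2\lesssim\int_G\|Z\|_{L^{3/2}(\nu)}^2.$$
By (6) the right side is $O(\gamma^{4/3}|F|)$. So the generations have total length $\lesssim(1+\gamma^{4/3}\epsilon^{-2}\rho^{-2})|F|$. Summing over $F$ and using (4),
$$\sum_{I\in\mathcal S}|I|\lesssim(\gamma^{-1}+\gamma^{1/3}\epsilon^{-2}\rho^{-2})\|g\|_1\lesssim\epsilon^2\rho^{-2}\|g\|_1.$$

It remains to check the approximation. If $I\in\mathcal T_F\setminus\mathcal S$, then $\pi(I)$ lies between $I$ and an interval of generation $0$. It therefore belongs to $\mathcal T_F$ and to one of its generations. By construction $\|z_I-z_{\pi(I)}\|_{L^{3/2}(\nu)}\le\epsilon\rho$. So, on $I$,
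$$|B_I(f,P)-B_{\pi(I)}(f,P)|\le\sum_\xi|c_\xi|\,|z_I(\xi)-z_{\pi(I)}(\xi)|\lesssim\epsilon,$$
and (5) gives the claim. If $I$ lies in no $\mathcal T_F$, then $P_{I^*}=0$ and no member of $\mathcal S$ contains $I$. Again (5) gives the claim. ∎

*Proof of Proposition 3.* Apply Lemma 4 with $\epsilon_n=2^{-n}\epsilon$, $n\ge0$, obtaining $\rho_n$, $\mathcal S_n$, $\pi_n$ and $Y_I^n$. Define nonnegative functions by
$$\mathcal E_n^2=\sum_{I\in\mathcal S_n\cup\mathcal S_{n+1}}|Y_I^{n+1}-Y_I^n|^2,\qquad\mathcal E_*^2=\sum_{I\in\mathcal S_0}|B_I(f,g)-Y_I^0|^2.$$
By (2) and (3), the summand for $I$ in $\mathcal E_n^2$ has integral $O(\rho_n^2|I|)$. Since $\rho_n/\rho_{n+1}$ is constant, Lemma 4 gives $\|\mathcal E_n\|_2^2\lesssim\epsilon_n^2\|g\|_1$. Likewise $\|\mathcal E_*\|_2^2\lesssim\epsilon^2\|g\|_1$.

Given $I\in\mathcal T$, let $I'$ be the smallest member of $\mathcal S_n\cup\mathcal S_{n+1}$ containing it. Then $\pi_n(I')=\pi_n(I)$ and $\pi_{n+1}(I')=\pi_{n+1}(I)$. Hence
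$$|Y_I^{n+1}-Y_I^n|\le C\epsilon_n+\mathcal E_n.$$
This also holds if there is no such $I'$. Similarly,
$$|Y_I^0|\le\max_{I'\in\mathcal S_0}B_{I'}(f,g)+C\epsilon+\mathcal E_*.$$
By (2) and (3), $Y_I^n\to B_I(f,g)$ uniformly. Summing the telescoping series proves the proposition, with $\mathcal S=\mathcal S_0$ and $\mathcal E=\mathcal E_*+\sum_n\mathcal E_n$. ∎

## 5. Riesz products

A *Riesz product of degree $d\ge0$* is a function
$$R(x)=\prod_{i=1}^d\frac{2+\cos2\pi(\xi_ix+\theta_i)}3,\qquad\xi_i,\theta_i\in\mathbb R.$$
Repeated factors are allowed. Note that $3^{-d}\le R\le1$. We call $R$ *$J$-periodic* if every $\xi_i$ lies in $|J|^{-1}\mathbb Z$. Riesz products on $\mathbb T$ have integer frequencies.

The next lemma is a version of the Croot–Sisask–Sanders argument. We include the proof.

**Lemma 5.** *Let $m\ge2$ be an integer, and let $\mu,\nu$ be probability densities on $\mathbb T$ bounded by $e^m$. Suppose $S\subset\mathbb T$ satisfies*
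$$\iint1_S(x+y)\mu(x)\nu(y)\,dx\,dy\ge0.9.$$
*Then $\int_SR\ge\frac12\int R$ for some Riesz product $R$ on $\mathbb T$ of degree $m^{O(1)}$.*

*Proof.* Put $k=5m$ and $h(x)=\int1_S(x+y)\nu(y)\,dy$. For $\mathbf y\in\mathbb T^n$ let $h_{\mathbf y}(x)=\frac1n\sum_i1_S(x+y_i)$. If the $y_i$ are independent with density $\nu$, Hoeffding's inequality gives $\mathbb E\|h_{\mathbf y}-h\|_m^m\le(C\sqrt{m/n})^m$. So for some $n=O(m^3)$ the set
$$\mathcal G=\{\mathbf y:\|h_{\mathbf y}-h\|_m\le1/(60k)\}$$
has probability at least $1/2$. Its Haar measure is then at least $\frac12e^{-mn}$.

By Fubini there is $\mathbf y\in\mathcal G$ for which $\Theta=\{t:\mathbf y+(t,\dots,t)\in\mathcal G\}$ has measure at least $\frac12e^{-mn}$. Every $t\in\Theta$ satisfies $\|h(\cdot+t)-h\|_m\le1/(30k)$.

With $t_1,\dots,t_k$ independent and uniform on $\Theta$, define
$$\Psi(t)=\mathbb E\int h(x+t+t_1+\dots+t_k)\,\mu(x)\,dx.$$
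Since $\|\mu\|_{m/(m-1)}\le e$, we have $\Psi(0)\ge0.9-e/30\ge0.8$. Also $\sum|\hat\Psi|\le\|\mu\|_2\|\nu\|_2\le e^m$. The frequencies outside
$$\Delta=\{\xi:|\widehat{1_\Theta}(\xi)|\ge|\Theta|/2\}$$
contribute at most $2^{-k}e^m\le0.01$ to this sum.

We next use Chang's argument [Cha]. Let $\xi_1,\dots,\xi_d$ be a maximal subset of $\Delta$ with no nontrivial relation with coefficients in $\{0,\pm1\}$. Every element of $\Delta$ is a $\{0,\pm1\}$-combination of these. Choose phases so that $Q(t)=\sum\cos2\pi(\xi_it+\theta_i)$ has mean at least $d/2$ on $\Theta$. Jensen's inequality, and the bound $e^{s/2}\le\cosh\frac12+s\sinh\frac12$ for $|s|\le1$, give
$$|\Theta|e^{d/4}\le\int e^{Q/2}\le\cosh^d(1/2)\le e^{d/8}.$$
Thus $d=O(m^4)$.

Write $\|\cdot\|$ for the distance to $\mathbb Z$. The Fourier expansion shows that $\Psi(t)\ge0.7$ whenever $\|\xi_it\|\le e^{-m}/(100d)$ for all $i$. Let $\Xi$ be the list of the $D=O(m^5)$ frequencies $2^j\xi_i$ with $0\le j\le Cm$. Since $\|2\alpha\|=2\|\alpha\|$ when $\|\alpha\|\le1/4$, for large $C$ we get $\Psi\ge0.7$ on
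$$B=\{t:\|\xi t\|\le1/4\text{ for all }\xi\in\Xi\}.$$

Let $R_0(t)=\prod_{\xi\in\Xi}(2+\cos2\pi\xi t)/3$. Off $B$ we have $R_0\le2/3$. We have $R_0\ge5/6$ on the set where every $\|\xi t\|\le1/(10D)$, and by pigeonholing this set has measure at least $(10D)^{-D}$. Hence, for some $N=O(D^2)$, the Riesz product $R=R_0^N$ has at least $0.9$ of its mass in $B$. (If $d=0$, take $R=1$.)

So $\int\Psi R\ge\frac12\int R$. Since $\Psi$ is an average of translates of $1_S$, some translate of $R$ has the required property. ∎

The next proof is the sifting argument of [KM].

**Lemma 6.** *There is an absolute integer $C_0$ with the following property. Let $\ell\ge2$ be an integer and $u,v,w:\mathbb T\to[0,1]$. Suppose $\int uR\le c\int R$ for all Riesz products on $\mathbb T$ of degree at most $\ell^{C_0}$. Then*
$$\iint u(y+z)v(y)w(z)\,dy\,dz\le60c\int v\int w+e^{-\ell}.$$

*Proof.* Put $F(z)=\int u(y+z)v(y)\,dy$ and $\alpha=\|F\|_\ell$. We may assume $\int Fw>e^{-\ell}$. Then $\alpha\ge e^{-\ell}$ and $\int w\ge e^{-\ell}$, so Hölder's inequality gives $\int Fw\le e\alpha\int w$. It suffices to show that $\alpha\le20c\int v$.

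Let $S=\{F\ge\alpha/10\}$, so that $\int_{S^c}F^\ell\le\alpha^\ell/100$. For $\mathbf s\in\mathbb T^\ell$ put
$$a_{\mathbf s}(x)=\prod_iu(s_i+x),\qquad b_{\mathbf s}(y)=\prod_iv(s_i-y).$$
Then $\int a_{\mathbf s}(x)b_{\mathbf s}(y)\,d\mathbf s=F(x+y)^\ell$. Hence for some $\mathbf s$,
$$\iint a_{\mathbf s}(x)b_{\mathbf s}(y)\big(1-10\cdot1_{S^c}(x+y)\big)\,dx\,dy\ge\alpha^\ell/2\ge e^{-2\ell^2}.$$
After normalization, $a_{\mathbf s}$ and $b_{\mathbf s}$ satisfy the hypotheses of Lemma 5 with $m=2\ell^2$. Let $R$ be the resulting Riesz product. Applying our hypothesis to its translates,
$$\frac\alpha{20}\int R\le\int FR=\int v(y)\int u(x)R(x-y)\,dx\,dy\le c\int v\int R.\qquad∎$$

Say that $u$ is *$(c,D)$-spread on $J$* if $\int_JuR\le c\int_JR$ for every $J$-periodic Riesz product of degree at most $D$. Put $K=1+2/|\beta|$ and
$$\mathsf T_J(u,v)(x)=\frac{1_J(x)}{|J|}\int_{\mathbb R}u(x+t)v(x+\beta t)\,dt.$$

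**Lemma 7.** *Let $0\le u\le1_J$ be $(c,\ell^{C_0})$-spread on $J$. Let $R$ be any Riesz product of degree at most $d$, and let $0\le v\le1_{KJ}$ and $0\le w\le1_J$. Then*
$$\int\mathsf T_J(uR,v)\,w\le60c\int\mathsf T_J(R,v)\,w+C3^de^{-\ell}|J|.$$
*The same holds with the two arguments of $\mathsf T_J$ exchanged.*

*Proof.* Let $(a,b)$ be $(1,\beta)$ in the first case and $(\beta,1)$ in the second. Use the coordinates $y=\frac ab(x+bt)$ and $z=(1-\frac ab)x$, for which $y+z=x+at$. Then $v$ becomes a function of $y$ and $w$ a function of $z$, each supported in $O(1)$ intervals of length $|J|$. It therefore suffices to prove
$$\iint(uR)(y+z)v(y)w(z)\,dy\,dz\le60c\iint R(y+z)v(y)w(z)\,dy\,dz+3^de^{-\ell}|J|^2$$
when each of $v,w$ is supported in one such interval.

For $R=1$ this is Lemma 6 on $\mathbb R/|J|\mathbb Z$, since $u$ is at most its periodization. In general, apply to each factor of $R$ the identity
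$$\frac{2+\cos2\pi(\phi+\psi)}3=\frac83\int_0^1\cos^2\pi(\phi+\omega)\,\cos^2\pi(\psi-\omega)\,d\omega.$$
If $R$ has degree $n\le d$, this gives $R(y+z)=(8/3)^n\int_{\mathbb T^n}P_\omega(y)Q_\omega(z)\,d\omega$ with $0\le P_\omega,Q_\omega\le1$. Apply the case $R=1$ to $vP_\omega$ and $wQ_\omega$, and integrate in $\omega$. ∎

## 6. A structured majorant

**Proposition 8.** *Let $\mathcal J\subset\mathcal D^*$ be finite and let $f:\mathbb R\to[0,1]$ be integrable. Let $0<\lambda<1$, and let $k\ge1$ and $L\ge\max(2,\log(1/\lambda))$ be integers.*

*There are an integer $d\le L^{C_k}$ and finitely many atoms $(c_\alpha,J_\alpha,R_\alpha)$, where $c_\alpha>0$, $J_\alpha\in\mathcal J$, and $R_\alpha$ is a $J_\alpha$-periodic Riesz product of degree at most $d$, with the following properties. For $J\in\mathcal J$ write $\tilde f_J=\sum_{J_\alpha\supseteq J}c_\alpha R_\alpha$.*

1. *$\sum_\alpha c_\alpha\int_{J_\alpha}R_\alpha\le k\lambda^{-1/k}\|f\|_1$.*
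2. *$\tilde f_J\le k6^d$ on $\mathbb R$.*
3. *For each $J\in\mathcal J$ there is $0\le f_J\le f1_J$ with $\int_J(f-f_J)\le\lambda|J|$ such that, whenever $0\le v\le1_{KJ}$ and $0\le w\le1_J$,*
$$\int\mathsf T_J(f_J,v)\,w\le60\int\mathsf T_J(\tilde f_J,v)\,w+Cke^{-L}|J|.$$
*The same holds with the arguments of $\mathsf T_J$ exchanged.*

*Proof.* Put $\tau_j=\lambda^{j/k}$, $d_k=L$, $d_{j-1}=(4d_j)^{C_0}$ and $d=d_1$.

For each level $j=1,\dots,k$ run the following selection. Start with the function $m=1$, and visit the intervals $J\in\mathcal J$ in order of decreasing length. While $fm$ is not $(\tau_j,d_j)$-spread on $J$, choose a Riesz product $R$ witnessing this, record the atom $(\tau_{j-1},J,R)$, and replace $m$ by $m(1-R1_J)$.

Each step lowers $\int fm$ by more than $\tau_j\int_JR$. Since $\tau_{j-1}/\tau_j=\lambda^{-1/k}$, property 1 follows.

Each step also multiplies $m$ by at most $1-3^{-d_j}$ throughout $J$. No selection is possible on an interval on which $m\le\tau_j$, and $\tau_j\ge e^{-L}$. So the process terminates, and at most $1+3^{d_j}L\le6^{d_j}$ atoms of level $j$ have $J_\alpha$ containing a given $J$. This proves property 2.

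Fix $J$, and let $\mathcal A_j$ be the set of atoms of level $j$ with $J_\alpha\supseteq J$. Put $m_0=1$ and $m_j=\prod_{\alpha\in\mathcal A_j}(1-R_\alpha)$. Then $fm_j$ is $(\tau_j,d_j)$-spread on $J$. This holds by construction for $j\ge1$, and trivially for $j=0$.

Let $f_J=f(1-m_k)1_J$. Testing $fm_k$ against $R=1$ gives $\int_J(f-f_J)\le\lambda|J|$. Also
$$1-m_k=\sum_{j=1}^k(m_{j-1}-m_j)\le\sum_{j=1}^km_{j-1}(1-m_j)\le\sum_{j=1}^k\sum_{\alpha\in\mathcal A_j}m_{j-1}R_\alpha.$$
Apply Lemma 7 to each term, with $u=fm_{j-1}1_J$, $c=\tau_{j-1}$ and $\ell=4d_j$. The main terms sum to $60\int\mathsf T_J(\tilde f_J,v)\,w$. The errors at level $j$ sum to at most $C\,6^{d_j}3^{d_j}e^{-4d_j}|J|\le Ce^{-L}|J|$. ∎

## 7. Proof of Theorem 2

Write $A_s(u,v)(x)=\frac1{2s}\int_{-s}^su(x+t)v(x+\beta t)\,dt$.

**Lemma 9.** *Let $R,R'$ be Riesz products of degree at most $d$, where $d\ge2$, and let $s_0>0$. Among the scales $2^{-n}s_0$, $n\ge0$, there is a set $\Sigma$ of size $O(d^3)$ such that, pointwise,*
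$$\sup_{n\ge0}A_{2^{-n}s_0}(R,R')\le2\max_{s\in\Sigma}A_s(R,R').$$

*Proof.* Expand
$$R(x+t)R'(x+\beta t)=\sum_{\omega\in\Omega}b_\omega(x)e(\omega t).$$
Here $\sum|b_\omega(x)|\le1$, and $\Omega$ is the set of $\{0,\pm1\}$-combinations of at most $2d$ fixed real numbers.

Suppose the positive elements of $\Omega$ meet $2n$ dyadic blocks $[2^j,2^{j+1})$. We can then choose $n$ of these elements, each more than twice the previous one. Their $2^n$ subset sums are distinct, and each is an integer combination of the generators with coefficients in $[-n,n]$. So $2^n\le(2n+1)^{2d}$, and $n=O(d^2)$.

Put $\tau=9^{-d}/100$. Call a scale $s$ *critical* if $\tau\le|\omega|s\le1/\tau$ for some $\omega\in\Omega$. Each block produces $O(d)$ critical scales, so there are $O(d^3)$ in all.

At a noncritical scale,
$$\Big|A_s(R,R')-\sum_{|\omega|s<1}b_\omega\Big|\le2\pi\tau.$$
The set $\{\omega:|\omega|s<1\}$ is constant along each run of consecutive noncritical scales. Since $A_s(R,R')\ge9^{-d}$, two averages in the same run differ by a factor of at most $2$. Let $\Sigma$ consist of the critical scales and one scale from each maximal run. ∎

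We now prove Theorem 2. Put $\mathfrak m=\|f\|_1^{1/2}\|g\|_1^{1/2}$. Since $M_\beta(f,g)=M_{1/\beta}(g,f)$, we may assume from the outset that $\|g\|_1\le\mathfrak m$. Fix an integer $k\ge2/\eta$. Implied constants may now also depend on $k$.

**Restricting to few intervals.** Apply Proposition 3 with $\epsilon=\lambda$, and let $\mathcal J=\{I^*:I\in\mathcal S\}$. Then
$$\sum_{J\in\mathcal J}|J|\lesssim\lambda^{-94}\mathfrak m,\qquad|\{\mathcal E>\lambda\}|\lesssim\mathfrak m.$$

**Replacing $f$ and $g$.** Apply Proposition 8 to $f$ with $L=\lceil100\log(2/\lambda)\rceil$, obtaining atoms indexed by $\alpha$ and a degree bound $d_f$. Apply it to $g$ with $L+2d_f$ in place of $L$, obtaining atoms indexed by $\alpha'$. All degrees are at most some $d$ with $2\le d\le L^{O_k(1)}$.

For $I\in\mathcal S$ and $J=I^*$ we have
$$B_I(f,g)\le\kappa\mathsf T_J(f1_J,g1_J)\le C\lambda+\kappa\mathsf T_J(f_J,g_J).$$
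Only the values of $\tilde f_J$ on $KJ$ enter $\mathsf T_J(\tilde f_J,g_J)$. Use property 3 first for $f$ with $v=g_J$, and then for $g$ with $v=\tilde f_J1_{KJ}/(k6^{d_f})$. Since $6^{d_f}e^{-2d_f}\le1$, every $0\le w\le1_J$ satisfies
$$\int\mathsf T_J(f_J,g_J)\,w\le3600\int\mathsf T_J(\tilde f_J1_{KJ},\tilde g_J)\,w+Ce^{-L}|J|.$$

On the right side only $|t|\le K|J|$ contributes. Take $w$ to be the indicator of the set where $\mathsf T_J(f_J,g_J)$ exceeds $3600\,\mathsf T_J(\tilde f_J1_{KJ},\tilde g_J)$. This gives
$$\mathsf T_J(f_J,g_J)\le C1_JA_{K|J|}(\tilde f_J,\tilde g_J)+\mathcal R_J,\qquad\mathcal R_J\ge0,\quad\|\mathcal R_J\|_1\lesssim e^{-L}|J|.$$
Therefore $|\{\sum_J\mathcal R_J>\lambda\}|\lesssim\lambda^{-95}e^{-L}\mathfrak m\le\mathfrak m$. So, outside a set of measure $O(\mathfrak m)$,
$$\max_{I\in\mathcal T}B_I(f,g)\le C\lambda+C\mathcal N,\qquad\text{where }\ \mathcal N=\max_{J\in\mathcal J}1_JA_{K|J|}(\tilde f_J,\tilde g_J).\tag{7}$$

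**Estimating $\mathcal N$.** For each pair $\alpha,\alpha'$ whose intervals meet, apply Lemma 9 to $R_\alpha,R_{\alpha'}$ with $s_0=K|J_\alpha\cap J_{\alpha'}|$. Let $\mathcal Q_{\alpha\alpha'}$ be the family of $Q\in\mathcal D^*$ contained in $J_\alpha\cap J_{\alpha'}$ with $K|Q|\in\Sigma$. This family has overlap $O(d^3)$, and
$$\mathcal N\le2\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}\sum_{Q\in\mathcal Q_{\alpha\alpha'}}1_QA_{K|Q|}(R_\alpha,R_{\alpha'}).\tag{8}$$

Define
$$\Phi=\sum_\alpha c_\alpha1_{J_\alpha}MR_\alpha,\qquad\Phi'=\sum_{\alpha'}c_{\alpha'}1_{J_{\alpha'}}MR_{\alpha'}.$$
Periodicity and the weak $(1,1)$ inequality give $|\{x\in J_\alpha:MR_\alpha>s\}|\lesssim s^{-1}\int_{J_\alpha}R_\alpha$. Since $3^{-d}\le R_\alpha\le1$, integrating in $s$ yields $\int_{J_\alpha}MR_\alpha\lesssim d\int_{J_\alpha}R_\alpha$. Property 1 and Cauchy–Schwarz now give
$$\mathfrak n:=\int(\Phi\Phi')^{1/2}\lesssim d\,\lambda^{-1/k}\,\mathfrak m.$$

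Let $U=\{\Phi\Phi'>\lambda\}$ and $U'=\{M1_U>1/2\}$. Then $|U'|\lesssim|U|\le\lambda^{-1/2}\mathfrak n$.

If $Q\not\subset U'$, then $|Q\setminus U|\ge|Q|/2$. For such $Q$, the change of variables $(x,t)\mapsto(x+t,x+\beta t)$ gives
$$\int_QA_{K|Q|}(R_\alpha,R_{\alpha'})\lesssim|Q|\inf_Q\big(MR_\alpha\cdot MR_{\alpha'}\big)\le2\int_{Q\setminus U}MR_\alpha\cdot MR_{\alpha'}.$$
Inserting this in (8), we obtain
$$\int_{\mathbb R\setminus U'}\mathcal N\lesssim d^3\int_{\mathbb R\setminus U}\Phi\Phi'\le d^3\lambda^{1/2}\mathfrak n.$$
Consequently
$$|\{\mathcal N>\lambda\}|\lesssim d^3\lambda^{-1/2}\mathfrak n\lesssim d^4\lambda^{-1/2-1/k}\mathfrak m\lesssim\lambda^{-1/2-\eta}\mathfrak m,$$
because $d$ is bounded by a fixed power of $L$.

With (7), this shows that $|\{\max_{\mathcal T}B_I(f,g)>2C\lambda\}|\lesssim\lambda^{-1/2-\eta}\mathfrak m$, uniformly in $\mathcal T$. Replacing $\lambda$ by a constant multiple proves Theorem 2, and with it Theorem B and Corollary C. ∎

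## References

[AB] I. Assani, Z. Buczolich, *The $(L^1,L^1)$ bilinear Hardy–Littlewood function and Furstenberg averages*, Rev. Mat. Iberoam. 26 (2010).

[AG] N. J. Alves, L. Grafakos, *The endpoint behavior of the bilinear Hilbert transform*, arXiv:2611.11401.

[B] J. Bourgain, *Double recurrence and almost sure convergence*, J. Reine Angew. Math. 404 (1990).

[Cha] M.-C. Chang, *A polynomial bound in Freiman's theorem*, Duke Math. J. 113 (2002).

[Chr] M. Christ, *On certain elementary trilinear operators*, Math. Res. Lett. 8 (2001).

[CS] E. Croot, O. Sisask, *A probabilistic technique for finding almost-periods of convolutions*, Geom. Funct. Anal. 20 (2010).

[D] C. Demeter, *Divergence of combinatorial averages and the unboundedness of the trilinear Hilbert transform*, Ergodic Theory Dynam. Systems 28 (2008).

[DTT] C. Demeter, T. Tao, C. Thiele, *Maximal multilinear operators*, Trans. Amer. Math. Soc. 360 (2008).

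[GLLZ] L. Grafakos, L. Liu, S. Lu, F. Zhao, *The multilinear Marcinkiewicz interpolation theorem revisited: the behavior of the constant*, J. Funct. Anal. 262 (2012).

[H1] B. Hu, *Sparse domination and an extended $L^p$ range for the trilinear Hilbert transform*, arXiv:2610.39096.

[H2] B. Hu, *Weak $L^{2/3}$ bounds for the bilinear Hilbert transform*, arXiv:2611.13598.

[KM] Z. Kelley, R. Meka, *Strong bounds for 3-progressions*, FOCS 2023.

[L] M. Lacey, *The bilinear maximal functions map into $L^p$ for $2/3<p\le1$*, Ann. of Math. 151 (2000).

[O] OpenAI, *An $L^3$ bound for the trilinear Hilbert transform*, preprint (2026), github.com/openai/math.

[P] G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975).

[S] T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012).

[T] T. Tao, *Sum-difference exponents for boundedly many slopes, and rational complexity*, arXiv:2511.15135.
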